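# Metaproblems of Constraint Satisfaction: Linear Programming and Arc Consistency

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given a finite relational structure, does a prescribed algorithm solve its constraint satisfaction problem? For the basic linear programming relaxation this question was not known to be decidable, and for arc consistency it was only known to be NP-hard and in EXPTIME. We prove that both questions are EXPTIME-complete, already for core digraphs. Decidability comes from a proof of the conjecture that a clone on a $d$-element set with symmetric operations of arities up to $d$ has symmetric operations of all arities.

## 1 Introduction

The systematic study of constraint satisfaction with a fixed template goes back to Feder and Vardi [13]. A template is a finite relational structure $\mathbb B$, and $\mathrm{CSP}(\mathbb B)$ asks whether a given structure maps homomorphically to $\mathbb B$. Bulatov [7] and Zhuk [23] proved that each such problem is in P or NP-complete. Many tractable cases are solved by simple algorithms that can be run on every template but are correct only on some. The *metaproblem* of such an algorithm is to decide whether it is correct on a given template.

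The best known of these algorithms is *arc consistency*. The templates it solves are said to have *width 1*, or *tree duality*. They were characterised by Feder and Vardi [13] and by Dalmau and Pearson [12]. Larose, Loten and Tardif [20] showed that recognising them is NP-hard, and Chen and Larose [10] placed the problem in EXPTIME. To our knowledge, neither bound has been improved since. For comparison, solvability by local consistency of some bounded width is NP-complete [10], and it is in P for cores [2].

A stronger algorithm is the *basic linear programming relaxation*. It solves precisely the templates with symmetric polymorphisms of all arities [19, 17]. This criterion has infinitely many conditions, and its decidability has been open. Following a possibility raised by Carvalho and Krokhin [9], Brady and Mui [6] conjectured that the arities up to the size of the domain suffice. They verified this for domains with at most four elements. For promise templates, which are pairs of structures, Larrauri [21] showed that the corresponding metaproblem is undecidable.

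In this paper we settle both metaproblems by showing that they are EXPTIME-complete. In particular, neither has a polynomial-time algorithm, even on cores. For the upper bound we prove the conjecture above for all finite domains. As a by-product, it is also decidable whether linear programming solves a given valued constraint language.

The lower bounds build on an idea from team semantics. Hella, Kuusisto, Meier and Vollmer [16] proved that satisfiability of propositional inclusion logic is EXPTIME-hard. They observed that inclusions between the projections of a set of tuples, called a *team*, can describe a *persistent set* in an exponentially large structure given by a circuit. Arc consistency also compares projections of teams. We turn their formula into a refutation calculus and build a template whose subsets encode the lines of this calculus. A directed cycle in the template then defeats both algorithms exactly when a refutation exists.

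Section 2 fixes notation and collects the results that we quote. Linear programming is treated in Section 3, with the upper bound in 3.1 and the lower bound in 3.2. Section 4 carries the arguments over to arc consistency. Section 5 discusses digraphs and valued languages, and Section 6 concludes.

## 2 Preliminaries

All structures are finite, have a finite relational signature, and are encoded by listing their tuples. We write $\mathbb X\to\mathbb B$ if there is a homomorphism from $\mathbb X$ to $\mathbb B$. When $\mathbb X$ is an instance of $\mathrm{CSP}(\mathbb B)$, its elements are *variables* and its tuples are *constraints*.

A *polymorphism* of $\mathbb B$ is an operation on $B$ that preserves every relation when applied coordinatewise. An operation $f$ is

- *idempotent* if $f(x,\dots,x)=x$ for all $x$,
- *cyclic* if it is invariant under cyclic shifts of its arguments,
- *symmetric* if it is invariant under all permutations of its arguments, and
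- *totally symmetric* if its value depends only on the set of its arguments.

A structure is a *core* if all its endomorphisms are automorphisms. Let $\mathbb B^c$ be the core of $\mathbb B$, expanded by all one-element unary relations. Then $\mathbb B$ has a cyclic, symmetric or totally symmetric polymorphism of a given arity if and only if $\mathbb B^c$ has one. Indeed, such polymorphisms transfer between a structure and its core. On a core, $x\mapsto f(x,\dots,x)$ is an automorphism, and composing $f$ with its inverse makes $f$ idempotent.

A *team* in a relation $R$ is a nonempty subset $T\subseteq R$. Its $i$-th projection is denoted by $\mathrm{pr}_iT$. The *power structure* $\mathcal P(\mathbb B)$ has the nonempty subsets of $B$ as elements, and it interprets a $k$-ary symbol $R$ as
$$\{(\mathrm{pr}_1T,\dots,\mathrm{pr}_kT)\mid T\text{ is a team in }R^{\mathbb B}\}.$$

*Arc consistency* (AC) accepts $\mathbb X$ if $\mathbb X\to\mathcal P(\mathbb B)$. The *basic linear programming relaxation* (BLP) replaces teams by probability distributions. It accepts $\mathbb X$ if there are distributions $\mu_x$ on $B$, one for each variable, such that for each constraint $R(x_1,\dots,x_k)$ some distribution on $R^{\mathbb B}$ has the marginals $\mu_{x_1},\dots,\mu_{x_k}$.

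Both tests run in time polynomial in the sizes of $\mathbb X$ and $\mathbb B$, and both accept whenever $\mathbb X\to\mathbb B$. A test *solves* $\mathrm{CSP}(\mathbb B)$ if it accepts no other instances. The problems $\mathrm{META(AC)}$ and $\mathrm{META(BLP)}$ ask, given $\mathbb B$, whether the respective test solves $\mathrm{CSP}(\mathbb B)$. Hardness always refers to polynomial-time many-one reductions.

**Proposition 1.** *Let $\mathbb B$ be a structure.*

1. *AC solves $\mathrm{CSP}(\mathbb B)$ iff $\mathcal P(\mathbb B)\to\mathbb B$ iff $\mathbb B$ has totally symmetric polymorphisms of all arities [13, 12].*
2. *BLP solves $\mathrm{CSP}(\mathbb B)$ iff $\mathbb B$ has symmetric polymorphisms of all arities [19, 17].*

We use standard notions of universal algebra. A *clone* is a set of operations that contains the projections and is closed under composition. For an algebra $\mathbf A$, the class $\mathsf{HS}(\mathbf A)$ consists of the homomorphic images of its subalgebras. An algebra is *idempotent* if all its operations are, and in that case every congruence class is a subuniverse. It is a *module reduct* if its universe can be made into a module in which all its operations have the form $\sum_i r_ix_i$.

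**Proposition 2** ([4, 18, 22]). *Let $\mathbf A$ be a finite idempotent algebra such that $\mathsf{HS}(\mathbf A)$ contains no module reduct with more than one element. Let $\mathbb B$ be a structure on $A$ whose relations are subuniverses of powers of $\mathbf A$. Let $\mathbb Y$ be an instance such that, for all $y\in Y$ and $a\in A$, some homomorphism $\mathbb Y\to\mathcal P(\mathbb B)$ maps $y$ to $\{a\}$. Then $\mathbb Y\to\mathbb B$.*

Here the assumption on $\mathbf A$ means that its variety omits the unary and affine types [22], so $\mathbb B$ has bounded width [4]. The assumption on $\mathbb Y$ means that singleton arc consistency removes no value. Kozik [18] proved that this test solves every template of bounded width.

The *incidence graph* of a structure is the bipartite multigraph with an edge between a constraint and a variable for each occurrence of the variable in the constraint. The *girth* of the structure is the length of a shortest cycle in this graph. We need the sparse incomparability lemma in the following form.

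**Proposition 3** ([13]). *For all structures $\mathbb X,\mathbb B$ of the same signature and every $g$, there is a structure $\mathbb Y$ of girth greater than $g$ such that $\mathbb Y\to\mathbb X$, and $\mathbb Y\to\mathbb B$ implies $\mathbb X\to\mathbb B$.*

## 3 Complexity of the Metaproblem for Linear Programming

### 3.1 Upper bound for linear programming

We first show that finitely many arities decide the criterion of Proposition 1(2). The main step is to find constant tuples in relations with a transitive group of symmetries.

Three ingredients are borrowed. The reduction to simple algebras follows Barto and Kozik's proof of the cyclic term theorem [3]. The growth of measure along a constraint appears in their analysis of relaxations [5]. Instances of large girth have been used against consistency tests in [13, 1, 11].

Say that an algebra $\mathbf A$ has the *fixed point property* if every algebra in $\mathsf{HS}(\mathbf A)$ has an element that is fixed by all its automorphisms. This property is inherited by the members of $\mathsf{HS}(\mathbf A)$. In an idempotent module reduct every translation $x\mapsto x+c$ is an automorphism. Hence a finite idempotent algebra with the fixed point property satisfies the assumption of Proposition 2.

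Let $\mu$ be a probability distribution with support $A$. A relation $R\subseteq A^k$ is *$\mu$-balanced* if some distribution with support exactly $R$ has all its marginals equal to $\mu$. Such a relation projects onto $A$ in every coordinate.

For coordinates $i,j$, we view $\mathrm{pr}_{ij}R=\{(r_i,r_j)\mid r\in R\}$ as a bipartite graph between two copies of $A$. The relation $R$ is *linked* if this graph is connected whenever $i\ne j$.

**Lemma 4.** *Let $\mathbf A$ be a finite idempotent algebra with the fixed point property. Let $R_1,\dots,R_t$ be $\mu$-balanced, linked subuniverses of $\mathbf A^k$. Then $R_1\cap\dots\cap R_t$ contains a constant tuple.*

*Proof.* Let $R$ be one of the relations, and let $\pi$ be a distribution witnessing that it is balanced. For $i\ne j$ and $S\subseteq A$, put $S'=\{r_j\mid r\in R,\ r_i\in S\}$. If $S=A$, then $S'=A$. We claim that
$$\mu(S')>\mu(S)\quad\text{whenever }\emptyset\ne S\ne A.\tag{1}$$
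The event $r_i\in S$ is contained in the event $r_j\in S'$, and their probabilities under $\pi$ are $\mu(S)$ and $\mu(S')$. If these numbers were equal, the events would coincide on $R$, because $\pi$ has support $R$. Then the left copy of $S$ and the right copy of $S'$ would together form a union of components of $\mathrm{pr}_{ij}R$. This contradicts connectedness and proves (1).

Let $\mathbb B=(A,R_1,\dots,R_t)$, and let $\mathbb X$ be the one-element structure in which all $t$ relations are nonempty. We have to show that $\mathbb X\to\mathbb B$. Put $q=2^{|A|}$, and take $\mathbb Y$ of girth greater than $4q$ from Proposition 3. By Proposition 2 it is enough to construct, for given $y\in Y$ and $a\in A$, a homomorphism $x\mapsto S_x$ from $\mathbb Y$ to $\mathcal P(\mathbb B)$ with $S_y=\{a\}$.

The vertices of the incidence graph at distance at most $2q$ from $y$ form a tree with root $y$. We put $S_y=\{a\}$ and proceed away from the root. Consider a constraint $R(x_1,\dots,x_k)$ in the tree, with parent $x_i$. Assign to it the team
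$$T=\{r\in R\mid r_i\in S_{x_i}\},$$
and put $S_{x_j}=\mathrm{pr}_jT$ for $j\neq i$. We also have $\mathrm{pr}_iT=S_{x_i}$, so this constraint is satisfied in $\mathcal P(\mathbb B)$.

By (1), the measures of the sets along a branch increase strictly until the set $A$ is reached. As $A$ has fewer than $q$ nonempty subsets, $S_x=A$ holds for all variables at distance $2q$. Put $S_x=A$ for all variables outside the tree. Every constraint $R(x_1,\dots,x_k)$ outside the tree now has $S_{x_1}=\dots=S_{x_k}=A$, and it is satisfied by the team $T=R$. ∎

**Lemma 5.** *Let $\mathbf A$ be a finite idempotent algebra with the fixed point property. Let $R$ be a nonempty subuniverse of $\mathbf A^m$ that is invariant under a transitive group $G$ of permutations of the coordinates. Then $R$ contains a constant tuple.*

*Proof.* We use induction on $|A|$, the case $|A|=1$ being trivial. By transitivity, all projections of $R$ equal the same subuniverse. If this subuniverse is proper, the induction hypothesis applies. So assume that it is $A$.

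Suppose that $\mathbf A$ has a congruence $\theta$ other than equality and $A^2$. By induction, the image of $R$ in $(\mathbf A/\theta)^m$ contains a constant tuple. Thus $R\cap K^m\ne\emptyset$ for some $\theta$-class $K$. Since $K$ is a proper subuniverse and $R\cap K^m$ is $G$-invariant, a second use of the induction hypothesis gives a constant tuple in $R$.

It remains to treat the case where $\mathbf A$ is simple. By transitivity, all marginals of the uniform distribution on $R$ equal the same distribution $\mu$, and $\mu$ has support $A$. Let $H$ be the group of those automorphisms of $\mathbf A$ that preserve $\mu$.

Consider a graph $\mathrm{pr}_{ij}R$. It has no isolated vertices. On each of its two sides, lying in the same component is a congruence of $\mathbf A$, being the transitive closure of the compatible relation of having a common neighbour. If one of these congruences is $A^2$, the graph is connected. Otherwise both are equality, and $\mathrm{pr}_{ij}R$ is the graph of an automorphism. This automorphism carries the $i$-th marginal to the $j$-th, so it belongs to $H$.

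Write $i\sim j$ if $\mathrm{pr}_{ij}R$ is the graph of a bijection. This is an equivalence relation. Choose one coordinate from each class, and let $R'\subseteq A^k$ be the projection of $R$ to the chosen coordinates. Then $R'$ is $\mu$-balanced and linked. For all $\alpha_1,\dots,\alpha_k\in H$, the same is true of the subuniverse
$$\{r\in A^k\mid(\alpha_1(r_1),\dots,\alpha_k(r_k))\in R'\}.$$
Applying Lemma 4 to all these relations at once, we see that
$$E=\{c\in A\mid(\alpha_1(c),\dots,\alpha_k(c))\in R'\text{ for all }\alpha_1,\dots,\alpha_k\in H\}$$
is nonempty.

The set $E$ is a subuniverse, and every member of $H$ restricts to an automorphism of it. By the fixed point property, some $c\in E$ is fixed by all of $H$. We have $(c,\dots,c)\in R'$, so this tuple extends to some $r\in R$. Every coordinate of $r$ is the image of a chosen coordinate under a member of $H$. Hence $r=(c,\dots,c)$. ∎

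**Theorem 6.** *The following are equivalent for a finite idempotent algebra $\mathbf A$.*

1. *$\mathbf A$ has symmetric term operations of all arities.*
2. *$\mathbf A$ has symmetric term operations of arities $1,\dots,|A|$.*
3. *$\mathbf A$ has the fixed point property.*

*Proof.* Clearly (1) implies (2). Assume (2), and let $\mathbf S\in\mathsf{HS}(\mathbf A)$. Then $\mathbf S$ has a symmetric term operation of arity $|S|$. Its value on a list of all elements of $S$ is fixed by every automorphism of $\mathbf S$. This proves (3).

Assume (3), and fix an arity $m$. The $m$-ary term operations form a subuniverse $F$ of $\mathbf A^{A^m}$. The symmetric group of degree $m$ acts on the index set $A^m$ by permuting entries, and $F$ is invariant under this action. Let $O_1,\dots,O_s$ be the orbits in $A^m$. Let $F_j$ consist of those $f\in F$ that are constant on each of $O_1,\dots,O_j$. Every $F_j$ is an invariant subuniverse, and $F_0=F$ is nonempty.

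Suppose that $F_{j-1}$ is nonempty. Its projection to $O_j$ is a nonempty subuniverse of $\mathbf A^{O_j}$ that is invariant under a transitive group. By Lemma 5 this projection contains a constant tuple, so $F_j$ is nonempty. Therefore $F_s$ is nonempty, and its members are symmetric. ∎

Idempotence can be removed, which gives the conjecture of [6].

**Corollary 7.** *If a clone $\mathcal C$ on a finite set $D$ contains symmetric operations of arities $1,\dots,|D|$, then it contains symmetric operations of all arities.*

*Proof.* Choose a unary $e\in\mathcal C$ whose image $E$ has least size. Replacing $e$ by a power, we may assume that $e\circ e=e$.

Let $f\in\mathcal C$ be symmetric of arity $k\le|E|$. The map $u(x)=e(f(x,\dots,x))$ permutes $E$, since otherwise $u\circ e$ would have a smaller image. Choose $j\ge1$ such that $u^j$ is the identity on $E$. Then $f_k=u^{j-1}\circ e\circ f$ belongs to $\mathcal C$, is symmetric, takes values in $E$, and is idempotent on $E$.

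By Theorem 6, the algebra $(E;f_1,\dots,f_{|E|})$ has a symmetric term operation of any given arity $m$. This operation is the restriction of some $g\in\mathcal C$, and $g(e(x_1),\dots,e(x_m))$ is a symmetric member of $\mathcal C$. ∎

The bound $|D|$ is optimal when $|D|$ is a prime $p$. The directed cycle on $\mathbb Z_p$ has the symmetric polymorphisms $k^{-1}(x_1+\dots+x_k)$ for $k<p$. It has none of arity $p$, since applying one to its $p$ edges would give a loop.

**Theorem 8.** *$\mathrm{META(BLP)}$ is in EXPTIME.*

*Proof.* Given $\mathbb B$, compute $\mathbb B^c$ by exhaustive search, and let $d$ be its number of elements. For each $k\le d$ we build an instance $\mathbb X_k$. Its variables are the $k$-element multisets over the universe of $\mathbb B^c$. For every relation $R$ of $\mathbb B^c$ and all $r^1,\dots,r^k\in R$, it has an $R$-constraint whose $i$-th variable is the multiset of $r^1_i,\dots,r^k_i$. Homomorphisms $\mathbb X_k\to\mathbb B^c$ correspond to symmetric $k$-ary polymorphisms, and $\mathbb X_k$ can be built in exponential time.

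We search for a homomorphism by self-reduction, as in [10]. Go through the variables $x$ of $\mathbb X_k$ in turn. For each, add the constraint $x\in\{b\}$ for the first $b$ such that BLP accepts the resulting instance. Reject if there is no such $b$, or if the final assignment is not a homomorphism. Accept if the search succeeds for every $k\le d$. The total running time is exponential.

If the algorithm accepts, then $\mathbb B^c$ has symmetric polymorphisms of arities $1,\dots,d$. By Corollary 7 it has them in all arities. So does $\mathbb B$, and BLP solves $\mathrm{CSP}(\mathbb B)$.

Conversely, suppose that BLP solves $\mathrm{CSP}(\mathbb B)$. By Proposition 1 it also solves $\mathrm{CSP}(\mathbb B^c)$, and every $\mathbb X_k$ is satisfiable. Each step of the search then finds a value and keeps the instance satisfiable. Hence the algorithm accepts. ∎

### 3.2 Lower bound for linear programming

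Our reduction starts from the succinct persistent set problem of [16].

**Definition 9.** Let $C$ be a Boolean circuit with $3l$ input gates. A set $P\subseteq\{0,1\}^l$ is *persistent* if for every $a\in P$ there are $b,c\in P$ such that $C$ accepts $abc$. The problem S-PER asks, given $C$, whether some persistent set contains $1^l$.

**Proposition 10** ([16, Section 3.2]). *S-PER is EXPTIME-hard.*

In [16], a positive instance is witnessed by a team of accepting computations of $C$. The second and third inputs of each member must occur as first inputs of members, and so must $1^l$. We set up a calculus for proving that no such team exists.

Let $g_1,\dots,g_s$ be the gates of $C$. The first $3l$ of them are the inputs, and the others are AND, OR and NOT gates of fan-in at most two. Let $n$ be the least prime greater than $s$. We call the elements of $\mathbb Z_n$ *cells*, and we give every cell three *slots*.

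For $1\le i\le l$, the three slots of cell $i$ hold the $i$-th bits of the three inputs $a$, $b$ and $c$. For $3l<i\le s$, the first slot of cell $i$ holds the value of $g_i$. The other slots are unused.

A *pattern* assigns one of $0,1,*$ to each slot. It is thus a function $u\colon\mathbb Z_n\to\Sigma$, where $\Sigma=\{0,1,*\}^3$. A pattern without $*$ is a *row*. A row *matches* $u$ if it agrees with $u$ on all slots where $u$ is not $*$. For $a\in\{0,1\}^l$ and $\tau\in\{1,2,3\}$, let $[a]_\tau$ be the pattern that has $a$ in the $\tau$-th slots of cells $1,\dots,l$ and $*$ elsewhere.

The calculus has two kinds of *axioms*. One axiom has $0$ in the slot of the output gate. Further, for each non-input gate and each assignment of bits to the gate and its inputs that violates its truth table, there is an axiom with these bits. All other slots of an axiom contain $*$. A row therefore describes an accepting computation if and only if it matches no axiom.

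Each *rule* derives a pattern $w$ from two premises $u$ and $v$.

- **Weakening**, one rule for each slot $\sigma$ and bit $\beta$. Here $u=v$ has $*$ at $\sigma$, and $w$ is $u$ with $\beta$ at $\sigma$.
- **Merging**, one rule for each slot $\sigma$. Here $u$ has $0$ at $\sigma$, $v$ has $1$ at $\sigma$, and they agree elsewhere. The conclusion $w$ is $u$ with $*$ at $\sigma$.
- **Inclusion**, one rule for each $\tau\in\{2,3\}$. Here $u=v=[a]_1$ for some $a\in\{0,1\}^l$, and $w=[a]_\tau$.

The *goal* is the pattern $z=[1^l]_1$.

**Lemma 11.** *$C$ is a positive instance of S-PER if and only if $z$ is not derivable.*

*Proof.* Let $P$ be a persistent set containing $1^l$. Let $T$ be the set of rows that describe accepting computations with all three inputs in $P$. By persistence, $[a]_1$ is matched by a row of $T$ for every $a\in P$. In particular, $z$ is matched by a row of $T$.

On the other hand, no derivable pattern is matched by a row of $T$. This is clear for the axioms. A row that matches the conclusion of a weakening or merging step matches one of its premises. Finally, if a row of $T$ matches $[a]_\tau$, then $a\in P$, so some row of $T$ matches $[a]_1$. It follows that $z$ is not derivable.

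For the converse, let $P$ be the set of all $a$ such that $[a]_1$ is not derivable. It suffices to show that $P$ is persistent, so let $a\in P$. By the merging rules, any $*$ in a non-derivable pattern can be replaced by a bit so that the pattern stays non-derivable. Hence some non-derivable row $w$ matches $[a]_1$. By the weakening rules, $w$ matches no derivable pattern.

In particular $w$ matches no axiom, so it describes an accepting computation on some input $abc$. Moreover, $[b]_2$ and $[c]_3$ are not derivable. By the inclusion rules, neither are $[b]_1$ and $[c]_1$. Thus $b,c\in P$. ∎

The layout of the slots ensures that each rule acts on the cells separately. That is, a rule is given by a family $f=(f_i)_{i\in\mathbb Z_n}$ of partial functions from $\Sigma^2$ to $\Sigma$. It derives $w$ from $u$ and $v$ exactly when $w_i=f_i(u_i,v_i)$ for all $i$. This allows us to store a pattern $u$ as the *subset* $\{(i,u_i)\mid i\in\mathbb Z_n\}$ of a small template.

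The template $\mathbb B_C$ has the universe $B=(\mathbb Z_n\times\Sigma)\cup\{\bot\}$. The use of an absorbing extra element is familiar from hardness proofs in universal algebra; see [15]. The relations are as follows.

1. For each $b\in B$, the unary relation $\{b\}$.
2. For each axiom $u$, the unary relation $A_u=\{(i,u_i)\mid i\in\mathbb Z_n\}$.
3. For each rule $f$, the ternary relation $R_f$. It contains the *proper* triples $\bigl((i,\alpha),(i,\beta),(i,f_i(\alpha,\beta))\bigr)$ for which $f_i(\alpha,\beta)$ is defined. It also contains all triples whose first or second entry is $\bot$.
4. The binary relation $Q$. It contains the *proper* pairs $\bigl((i,z_i),(i+1,z_{i+1})\bigr)$ for $i\in\mathbb Z_n$, and all pairs with an entry $\bot$.

The template has $27n+1$ elements and $O(n)$ relations of arity at most three, so it can be computed from $C$ in polynomial time.

**Lemma 12.** *If $z$ is derivable, then $\mathbb B_C$ has no cyclic polymorphism of arity $n$.*

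*Proof.* Let $g$ be an $n$-ary polymorphism. For a pattern $u$, put
$$\hat g(u)=g\bigl((0,u_0),\dots,(n-1,u_{n-1})\bigr).$$
We show by induction that $\hat g(u)\ne\bot$ for all derivable $u$. If $u$ is an axiom, then $\hat g(u)\in A_u$. Suppose that a rule $f$ derives $w$ from $u$ and $v$. The $n$ triples $((i,u_i),(i,v_i),(i,w_i))$ lie in $R_f$, and hence so does $(\hat g(u),\hat g(v),\hat g(w))$. By induction its first two entries differ from $\bot$. It is therefore proper, and $\hat g(w)\ne\bot$.

In particular $\hat g(z)\neq\bot$. If $g$ were cyclic, then applying it to the $n$ proper pairs of $Q$ would give $(\hat g(z),\hat g(z))\in Q$. But the only loop of $Q$ is $(\bot,\bot)$. ∎

**Lemma 13.** *If $z$ is not derivable, then $\mathcal P(\mathbb B_C)\to\mathbb B_C$.*

*Proof.* Let $\mathcal F$ be the least family of subsets of $\mathbb Z_n\times\Sigma$ with the following two properties.

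- It contains all one-element sets and all nonempty subsets of the relations $A_u$.
- If $T$ is a team in some $R_f$ with $\mathrm{pr}_1T,\mathrm{pr}_2T\in\mathcal F$, then $\mathrm{pr}_3T\in\mathcal F$.

In the second condition all triples of $T$ are proper, since no member of $\mathcal F$ contains $\bot$.

We claim that every member of $\mathcal F$ is the graph of a partial function from $\mathbb Z_n$ to $\Sigma$, and that it is a derivable pattern if this function is total. This holds for the sets in the first condition, as $n\ge2$.

Let $T$ be as in the second condition, and assume the claim for its first two projections. A proper triple is determined by its first two entries, so $T$ contains at most one triple for each cell. The three projections of $T$ are therefore partial functions with the same domain. If this domain is $\mathbb Z_n$, then the first two are derivable, and the rule $f$ derives the third from them. This proves the claim.

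Since $n$ is prime, translation acts freely on the nonempty proper subsets of $\mathbb Z_n$. Choose an element of one set in each orbit, and translate this choice along the orbit. We obtain elements $\gamma(I)\in I$ such that
$$\gamma(I+1)=\gamma(I)+1\quad\text{whenever }\emptyset\ne I\ne\mathbb Z_n.\tag{2}$$
Put also $\gamma(\mathbb Z_n)=0$.

We now define $h\colon\mathcal P(\mathbb B_C)\to\mathbb B_C$. If $S\in\mathcal F$ has domain $I$, then $h(S)$ is the unique element of $S$ in cell $\gamma(I)$. If $S\notin\mathcal F$, then $h(S)=\bot$.

We have $h(\{b\})=b$ for all $b\in B$, and $h(S)\in S$ for all nonempty $S\subseteq A_u$. So $h$ preserves the unary relations.

Let $T$ be a team in $R_f$. If $\mathrm{pr}_1T$ or $\mathrm{pr}_2T$ is not in $\mathcal F$, then the image triple has $\bot$ as its first or second entry, and it lies in $R_f$. Otherwise all three projections are in $\mathcal F$ and have a common domain $I$. The image triple is then the triple of $T$ in cell $\gamma(I)$.

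Finally, let $T$ be a team in $Q$. Again we may assume that both projections are in $\mathcal F$. Then $T$ consists of the proper pairs that start in some set $I$ of cells, and its projections are the restrictions of $z$ to $I$ and to $I+1$. Since $z$ is not derivable, the claim gives $I\ne\mathbb Z_n$. By (2), the image pair is the proper pair that starts in cell $\gamma(I)$. ∎

**Theorem 14.** *$\mathrm{META(BLP)}$ is EXPTIME-hard.*

*Proof.* We reduce from S-PER by mapping $C$ to $\mathbb B_C$. If $C$ is positive, then Lemmas 11 and 13 and Proposition 1(1) give totally symmetric polymorphisms of all arities. Hence BLP solves $\mathrm{CSP}(\mathbb B_C)$. If $C$ is negative, then by Lemmas 11 and 12 there is no symmetric polymorphism of arity $n$. Hence BLP does not solve $\mathrm{CSP}(\mathbb B_C)$. ∎

**Corollary 15.** *$\mathrm{META(BLP)}$ is EXPTIME-complete.*

## 4 Complexity of the Metaproblem for Arc Consistency

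The upper bound for arc consistency is known [10]. We recall the argument, which needs only a small change in the proof of Theorem 8.

**Proposition 16.** *$\mathrm{META(AC)}$ is in EXPTIME.*

*Proof.* Run the self-reduction on the single instance $\mathcal P(\mathbb B^c)$, with AC in place of BLP. This instance can be built in exponential time. If AC solves $\mathrm{CSP}(\mathbb B)$, then by Proposition 1(1) it solves $\mathrm{CSP}(\mathbb B^c)$ and the instance is satisfiable. So the search finds a homomorphism. Conversely, such a homomorphism gives totally symmetric polymorphisms of all arities for $\mathbb B^c$, and hence for $\mathbb B$. ∎

For the lower bound, the templates of Section 3.2 can be used as they are.

**Theorem 17.** *$\mathrm{META(AC)}$ is EXPTIME-hard.*

*Proof.* If $C$ is a positive instance of S-PER, then $\mathcal P(\mathbb B_C)\to\mathbb B_C$ by Lemmas 11 and 13. If it is negative, then $\mathbb B_C$ has no totally symmetric polymorphism of arity $n$ by Lemmas 11 and 12. Now apply Proposition 1(1). ∎

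**Corollary 18.** *Deciding whether a structure has width 1, or equivalently tree duality, is EXPTIME-complete.*

## 5 Discussion

The signature of $\mathbb B_C$ grows with $C$, so one may ask whether the hardness depends on having many relations. We show that a single binary relation is enough. We use the following special case of the results of Bulín, Delić, Jackson and Niven on the preservation of balanced identities.

**Proposition 19** ([8]). *From a structure $\mathbb A$ with a single nonempty relation one can compute, in polynomial time, a digraph $\mathcal D(\mathbb A)$ that is a core if and only if $\mathbb A$ is. For each arity, $\mathcal D(\mathbb A)$ has an idempotent totally symmetric polymorphism if and only if $\mathbb A$ has one. The same holds for idempotent cyclic polymorphisms.*

Combining all relations of $\mathbb B_C$ into their product would take exponential time. We therefore reduce their number to three first.

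**Theorem 20.** *$\mathrm{META(AC)}$ and $\mathrm{META(BLP)}$ are EXPTIME-complete on core digraphs.*

*Proof.* Let $R_1,\dots,R_M$ list the relations of $\mathbb B_C$ together with the unary relation $B$, each made ternary by repeating its last coordinate. Add new elements $\nu_1,\dots,\nu_M$ to $B$, obtaining $B'$. Let $\mathbb B'$ be the structure on $B'$ with the relations $\{\nu_1\}$,
$$N=\{(\nu_j,\nu_{j+1})\mid j<M\}\cup(\{\bot\}\times B'),$$
$$U=\bigcup_{j\le M}(\{\nu_j\}\times R_j)\ \cup\ (\{\bot\}\times (B')^3).$$

An endomorphism of $\mathbb B'$ fixes $\nu_1$, and by $N$ it fixes every $\nu_j$. By $U$ it then preserves every $R_j$. As the $R_j$ include all one-element relations on $B$, it is the identity. So $\mathbb B'$ is a core and all its polymorphisms are idempotent. Every polymorphism consequently preserves each $R_j$ and restricts to a polymorphism of $\mathbb B_C$. Hence, if $C$ is negative, $\mathbb B'$ has no cyclic polymorphism of arity $n$.

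If $C$ is positive, we extend the map $h$ of Lemma 13. Put $h(\{\nu_j\})=\nu_j$, and put $h(S)=\bot$ for all other $S\not\subseteq B$. This preserves $\{\nu_1\}$. Let $T$ be a team in $N$ or $U$. If $\mathrm{pr}_1T$ is not of the form $\{\nu_j\}$, then $h(\mathrm{pr}_1T)=\bot$, and the image tuple lies in the relation. If $\mathrm{pr}_1T=\{\nu_j\}$, then $T$ is either a single pair of $N$ or a subset of $\{\nu_j\}\times R_j$. In both cases the image tuple lies in the relation. Thus $\mathcal P(\mathbb B')\to\mathbb B'$.

Let $\mathbb A$ be the structure on $B'$ with the single relation $\{\nu_1\}\times N\times U$. It has polynomial size and the same polymorphisms as $\mathbb B'$. By Proposition 19, $\mathcal D(\mathbb A)$ is a core digraph. If $C$ is positive, it has totally symmetric polymorphisms of all arities. If $C$ is negative, it has no idempotent cyclic polymorphism of arity $n$. Being a core, it then has no cyclic polymorphism of that arity at all. Hardness follows from Proposition 1, and membership from Theorem 8 and Proposition 16. ∎

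Linear programming also applies to optimisation. A *valued language* $\Gamma$ on a finite set $D$ is a finite set of cost functions $\varphi\colon D^r\to\mathbb Q\cup\{\infty\}$. An instance asks for the minimum of a sum of such functions. A $k$-ary *fractional polymorphism* of $\Gamma$ is a distribution $\omega$ on $k$-ary operations such that
$$\mathbb E_{g\sim\omega}\,\varphi\bigl(g(t^1,\dots,t^k)\bigr)\le\frac1k\sum_{j=1}^k\varphi(t^j)$$
for all $\varphi\in\Gamma$ and all tuples $t^1,\dots,t^k$ of the arity of $\varphi$. It is *symmetric* if all operations in its support are.

Kolmogorov, Thapper and Živný [17] proved that the basic linear program gives the optimum of every instance over $\Gamma$ if and only if $\Gamma$ has symmetric fractional polymorphisms of all arities. They also proved that this holds whenever, for each $m$, the support of some fractional polymorphism generates a clone containing a symmetric $m$-ary operation.

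**Corollary 21.** *The basic linear program solves a valued language $\Gamma$ on $D$ if and only if $\Gamma$ has symmetric fractional polymorphisms of arities $1,\dots,|D|$. In particular, this property is decidable.*

*Proof.* Necessity is immediate from [17]. For sufficiency, let $d=|D|$ and let $\omega_1,\dots,\omega_d$ be such fractional polymorphisms. Choose $k\le d$ uniformly, then an injection $\iota\colon\{1,\dots,k\}\to\{1,\dots,d\}$ uniformly, and then $g\sim\omega_k$. The distribution of the $d$-ary operation $g(x_{\iota(1)},\dots,x_{\iota(k)})$ is a fractional polymorphism.

The clone generated by its support contains symmetric operations of arities $1,\dots,d$. By Corollary 7 it contains them in all arities, so the second result of [17] applies. Finally, the existence of each $\omega_k$ is the feasibility of a finite linear program. Its unknowns are indexed by the symmetric $k$-ary operations that preserve, for each $\varphi\in\Gamma$, the set of tuples of finite cost. ∎

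## 6 Conclusion

We have determined how hard it is to recognise the templates solved by arc consistency and by basic linear programming. The two problems have the same complexity: both are EXPTIME-complete, and they remain so on core digraphs. For linear programming, symmetric polymorphisms up to the size of the domain suffice, which makes the problem decidable for valued languages too.

We leave open the exact complexity in the valued case. Another question is whether a succinct version of our templates closes the gap between 2NEXPTIME and 3EXPTIME that Feier, Kuusisto and Lutz [14] left for rewriting monadic disjunctive Datalog programs into monadic Datalog.
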